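\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\bdry}{\partial_\infty M}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[The Dirichlet problem at infinity]{The optimal curvature bound for the Dirichlet problem at infinity on Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we determine how fast the curvature of a Hadamard manifold with $K_g\le -a^2<0$ may tend to $-\infty$ before the Dirichlet problem at infinity ceases to be solvable. The threshold is doubly exponential: the bound $Ric_g\ge -e^{\phi(r)}$ is sufficient when $\int^\infty e^{-ar}\phi(r)\,dr<\infty$, and this integral condition is sharp in every dimension $n\ge3$. The same threshold governs convexity at infinity, the $p$-Laplacian and the minimal graph equation. For the positive results a bound on the volume growth is enough.
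\end{abstract}

\maketitle
\noindent MSC2020 Classification: {\em 58J32, 53C21, 31C12.}\\
Keywords: {\em Dirichlet problem at infinity, convexity at infinity, Hadamard manifolds.}

\section{Introduction}

This article deals with the Dirichlet problem at infinity on a Hadamard manifold $(M,g)$, that is, a complete simply connected manifold of nonpositive sectional curvature. Such a manifold is compactified by its sphere at infinity $\bdry$, and the problem asks whether every continuous function on $\bdry$ has a continuous extension to $\overline M=M\cup\bdry$ which is harmonic in $M$. We write $r$ for the distance from a fixed point $o$.

The question goes back to the conjecture of Greene and Wu \cite{GW} that sufficiently negative curvature produces nonconstant bounded harmonic functions. Choi \cite{Choi} showed that, when $K_g\le-a^2<0$, it is enough to separate the points at infinity by convex sets. We shall say that $M$ is \emph{convex at} $\xi\in\bdry$ if every neighbourhood of $\xi$ in $\overline M$ contains a smoothly bounded open set $\Omega\subset M$ such that $M\setminus \Omega$ is convex and $\Omega$ contains all points of $M$ close enough to $\xi$. If this holds for all $\xi$, then $M$ is \emph{convex at infinity}. In 1983, Anderson \cite{And} and Sullivan \cite{Sul} solved the Dirichlet problem for pinched manifolds, $-b^2\le K_g\le -a^2$, the first by constructing such convex sets and the second by means of Brownian motion. Another proof was given by Anderson and Schoen \cite{AS}.

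In dimension two no lower bound is needed, because geodesics bound convex sets. In higher dimensions it cannot be removed. Ancona \cite{Anc} and Borb\'ely \cite{Bor2} constructed three-dimensional Hadamard manifolds with $K_g\le-1$ on which the Dirichlet problem is not solvable. Examples of this kind were studied further in \cite{ATU}, and in \cite{HR} for quasilinear equations. This raises the problem of finding the optimal lower bound.

Borb\'ely \cite{Bor1} showed that the curvature may decay at a small exponential rate. Hsu \cite{Hsu} proved solvability under the assumptions
\begin{equation}\label{hsu}
K_g\le -a^2,\qquad Ric_g\ge -Ce^{(2a-\delta)r},\qquad \delta>0 .
\end{equation}
Analytic proofs under similar bounds on the sectional curvature were found by Holopainen and V\"ah\"akangas \cite{HV}, who also treated the $p$-Laplacian, and by Ji \cite{Ji}. Ripoll and Telichevesky \cite{RT} obtained convexity at infinity, and solved the problem for minimal graphs, when $-e^{2ar}r^{-2-\delta}\le K_g\le -a^2$ for large $r$; see also \cite{CHR}. There are results of a different type as well, under pointwise pinching \cite{Cheng}, or under exponential volume growth together with local doubling and Poincar\'e inequalities \cite{HLV}. To our knowledge, no lower bound beyond the rate $-e^{2ar}$ was known to be sufficient.

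We show that the true threshold is one exponential higher, and we identify it. For an open set $U\subset\bdry$, let $V_U(r)$ be the volume of the part of $B(o,r)$ swept out by the rays from $o$ which end in $U$. Our main result requires no lower curvature bound at all.

\begin{thm}\label{theorem1}
Let $(M,g)$ be a Hadamard manifold of dimension $n\ge2$ with $K_g\le-a^2<0$, and let $U\subset\bdry$ be a nonempty open set such that
\begin{equation}\label{growth}
\int^\infty e^{-ar}\log\log V_U(r)\,dr<\infty .
\end{equation}
Then:
\begin{enumerate}
\item[(i)] $M$ is convex at every $\xi\in U$.
\item[(ii)] For every $1<p<\infty$ and $\varphi\in C(\bdry)$ there is a bounded $p$-harmonic function $u$ on $M$ such that $\lim_{x\to\xi}u(x)=\varphi(\xi)$ for all $\xi\in U$.
\end{enumerate}
\end{thm}

In particular, the bounded harmonic functions form an infinite-dimensional space as soon as a single cone satisfies \eqref{growth}, and this condition allows triply exponential volume growth. Taking $U=\bdry$ we obtain the following.

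\begin{cor}\label{corollary}
Let $(M,g)$ be a Hadamard manifold with $K_g\le-a^2<0$ and $Ric_g\ge-e^{\phi(r)}$, where $\phi:[0,\infty)\to[0,\infty)$ is nondecreasing and
\begin{equation}\label{criterion}
\int^\infty e^{-ar}\phi(r)\,dr<\infty .
\end{equation}
Then $M$ is convex at infinity, and the Dirichlet problem at infinity is uniquely solvable for the $p$-Laplace equation, $1<p<\infty$, and for the minimal graph equation.
\end{cor}

Condition \eqref{criterion} is also necessary.

\begin{thm}\label{theorem2}
Let $n\ge3$ and $a>0$. Let $\phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\phi(r)\ge e^{2ar/3}$ for large $r$, and assume that \eqref{criterion} fails. Then there is an $n$-dimensional Hadamard manifold with
$$-a^2e^{\phi(r)}\le K_g\le-a^2$$
which is not convex at infinity, and on which the Dirichlet problem at infinity is not solvable for the $p$-Laplace equation, for any $1<p<\infty$, nor for the minimal graph equation.
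\end{thm}

The assumption $\phi\ge e^{2ar/3}$ only keeps $\phi$ above a function which itself satisfies \eqref{criterion}. To illustrate the two results, let $n\ge3$ and consider the bounds
$$-\exp\big(e^{ar}r^{-\sigma}\big)\le K_g\le-a^2,$$
the first of them being required for large $r$. They guarantee solvability if and only if $\sigma>1$. By volume comparison, the manifolds of Theorem \ref{theorem2} also show that \eqref{growth} is sharp. We do not decide whether bounded harmonic functions exist in the absence of any growth assumption.

Our method has a point in common with the work of Bertrand and Sandeep \cite{BS} on Adams inequalities. They control the Green function of a pinched Hadamard manifold by composing a model kernel with the distance function, and they integrate such kernels over the pole by means of volume comparison. We divide the work between the two hypotheses in the same way. Our barriers are built from potentials $\sum_z e^{-\beta d(z,\cdot)}$. Each kernel is controlled by the Hessian comparison theorem, and the volume serves only to count the poles.

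The new point is the position of the poles. The classical barriers at distance $r$ are obtained by smoothing an angular function at that same distance, which is where the rate $e^{2ar}$ comes from. We place $N$ poles on a much smaller sphere, of radius $\rho$. When $a=1$, the directions to all of them, seen from distance $r$, agree up to $e^{\rho-r}$. The logarithm of the potential is the usual soft minimum of the distances, and its loss of convexity is therefore only of order $e^{2(\rho-r)}\log N$. Thus the geometry at radius $\rho$ provides barriers from the radius $\rho+\frac12\log\log N$ onwards. We patch these along nested cones, following the scheme of Anderson \cite{And}. The manifolds of Theorem \ref{theorem2} are warped products with a strong tangential drift, an idea due to Ancona \cite{Anc} and Borb\'ely \cite{Bor2}. What is new there is an explicit warping function with the least possible growth.

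The article has four sections. Section 2 collects the preliminary material, the barriers are constructed in Section 3, and Section 4 contains the proofs of the main results.

\section{Notation and Preliminaries}

In this section we fix the notation and list the facts which will be used later. We refer to \cite{Pet} for the comparison theorems and to \cite{HKM} for $p$-harmonic functions.

\subsection{Notation}
Rescaling the metric, we assume from now on that $a=1$. We write $d_z=d(z,\cdot)$ and $r=d_o$. The sphere $\bdry$ is identified with the unit sphere of $T_oM$, on which $\angle$ denotes the angular distance. For $x\neq o$, the unit vector $\theta(x)$ is defined by $x=\exp_o(r(x)\theta(x))$. The truncated cones $\{\angle(\theta,\xi)<\gamma,\ r>T\}$, together with their points at infinity, form a neighbourhood basis of $\xi$ in $\overline M$. For a $1$-form $\omega$ we write $\omega^2=\omega\otimes\omega$. The volume of a Euclidean $n$-ball of radius $\frac12$ is denoted by $c_n$.

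\subsection{Some results from Riemannian geometry}

\begin{thm}\label{comparison}
Let $(M,g)$ be a Hadamard manifold with $K_g\le-1$.
\begin{enumerate}
\item[(i)] On $M\setminus\{z\}$ we have $\Hess d_z\ge \coth (d_z)\,\big(g-(dd_z)^2\big)\ge g-(dd_z)^2$.
\item[(ii)] If two sides of a geodesic triangle have lengths $l_1,l_2$ and enclose the angle $\delta$, then the length $l$ of the third side satisfies
$$\cosh l\ge\cosh(l_1-l_2)+2\sinh l_1\sinh l_2\,\sin^2(\delta/2).$$
\item[(iii)] Every ball of radius $\frac12$ has volume at least $c_n$.
\end{enumerate}
\end{thm}

We shall use the second statement in the following form.

\begin{lem}\label{triangles}
Let $K_g\le-1$, $\rho\ge1$ and $x,z\in M$.
\begin{enumerate}
\item[(i)] If $r(z)\le\rho$ and $r(x)\ge\rho+1$, then $|\nabla d_z-\nabla r|(x)\le4e^{\rho-r(x)}$.
\item[(ii)] If $r(z)=\rho$, $r(x)\ge1$ and $\angle(\theta(x),\theta(z))\ge e^{6-\rho}$, then $d_z(x)\ge r(x)-\rho+8$.
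\end{enumerate}
\end{lem}

\begin{proof}
Put $r=r(x)$ and note that $\sinh t\ge\frac25e^t$ for $t\ge1$. For (i), let $\delta$ be the angle at $x$ of the triangle $oxz$. Since $d_z(x)\ge r-\rho\ge1$,
$$|\nabla d_z-\nabla r|^2=4\sin^2\frac\delta2\le\frac{2\cosh\rho}{\sinh r\,\sinh(r-\rho)}\le\frac{25}2\,e^{2(\rho-r)} .$$
For (ii), let $\delta$ be the angle at $o$. Using $\sin(\delta/2)\ge\delta/\pi$ we get
$$e^{d_z(x)}\ge\cosh d_z(x)\ge\frac8{25\pi^2}\,e^{r+\rho}\delta^2\ge e^{r+\rho-4}\,e^{12-2\rho}.\qedhere$$
\end{proof}

Next we recall the formulas of Bishop and O'Neill \cite{BO}.

\begin{thm}\label{warped}
Let $(B,g_B)$ be a surface of curvature $-1$, let $h>0$ be smooth on $B$, and give $B\times\Sph^{n-2}$ the metric $g_B+h^2g_{\Sph^{n-2}}$. The curvature operator preserves the decomposition
$$\Lambda^2TB\oplus(TB\otimes T\Sph^{n-2})\oplus\Lambda^2T\Sph^{n-2},$$
and it acts on the three summands as $-1$, as $-h^{-1}\Hess_Bh\otimes\mathrm{Id}$ and as $h^{-2}(1-|\nabla h|^2)$. The geodesics of $B$ are geodesics of the product. If $W$ is a function on $B$, its Hessian in the product is the direct sum of $\Hess_BW$ and of $\langle\nabla\log h,\nabla W\rangle$ times the metric of the fibre.
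\end{thm}

\subsection{The equations and the regularized maximum}
The $p$-Laplace equation and the minimal graph equation are
$$\dive\big(|\nabla u|^{p-2}\nabla u\big)=0,\qquad\dive\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0 .$$
Where $u$ is smooth and $\nabla u\ne0$, each left-hand side is a positive multiple of
\begin{equation}\label{operator}
\Delta u+b\,\Hess u(\nu,\nu),\qquad\nu=\nabla u/|\nabla u|,
\end{equation}
with $b=p-2$ in the first case and $b\in[-1,0]$ in the second. Both equations obey the comparison principle on bounded open sets. For the $p$-Laplacian, the Dirichlet problem in a geodesic ball is solvable for continuous data, and a uniformly bounded sequence of solutions has a subsequence converging locally uniformly to a solution. We shall also use the following theorem of Ripoll and Telichevesky \cite{RT}, whose strict convexity condition follows from convexity at infinity as defined above.

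\begin{thm}\label{RT}
Let $M$ be a Hadamard manifold with $K_g\le-a^2<0$ which is convex at infinity. Then the Dirichlet problem at infinity is solvable for every continuous boundary function, for the $p$-Laplace equation with $p>1$ and for the minimal graph equation.
\end{thm}

Finally, fix a smooth even probability density $\vartheta$ supported in $[-\frac12,\frac12]$ and put
$$\mathrm M(s_1,\dots,s_k)=\int_{\R^k}\max_i(s_i+\zeta_i)\,\prod_i\vartheta(\zeta_i)\,d\zeta .$$
This is the regularized maximum, see \cite[Chapter I, Lemma 5.18]{Dem}. It is smooth and convex, its partial derivatives are nonnegative with sum $1$, and
$$\max_i s_i\le\mathrm M(s_1,\dots,s_k)\le\max_i s_i+\tfrac12 .$$
An argument $s_j$ with $s_j\le\max_is_i-1$ may be omitted without changing the value.

\section{Barrier functions}

Throughout this section $K_g\le-1$, the open set $U\subset\bdry$ is fixed, and $0<\eps<\frac13$. Our aim is to find a function which behaves like $r$ in a small cone and is negative outside a slightly larger one.

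\subsection{Barriers: Definition and model case}
The model is the function $r$ itself. By Theorem \ref{comparison}, $e^{r}$ is convex, and the kernel $e^{-(n-1)r}$, which decays like the Green function of hyperbolic space, is superharmonic away from $o$. The next definition retains what is needed for these two facts.

\begin{defi}
A function $f$, smooth near $x\ne o$, is \emph{$\eps$-admissible} at $x$ if at this point
$$|\nabla f|\le1,\qquad|\nabla f-\nabla r|\le\eps,\qquad\Hess f\ge(1-\eps)g-dr^2 .$$
\end{defi}

\begin{lem}\label{admissible}
Let $f,f_1,\dots,f_k$ be $\eps$-admissible at $x$. Then at $x$:
\begin{enumerate}
\item[(i)] $\mathrm M(f_1,\dots,f_k)$ is $\eps$-admissible.
\item[(ii)] $\nabla f\ne0$ and $\Hess e^f\ge(1-3\eps)e^fg$.
\item[(iii)] $e^{-\kappa f}$ is a supersolution of the $p$-Laplace equation, provided that $\kappa>0$ and $(\kappa+1)(p-1)\le(1-3\eps)(n+p-2)$.
\end{enumerate}
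\end{lem}

\begin{proof}
The gradient of $\mathrm M(f_1,\dots,f_k)$ is a convex combination $\sum q_i\nabla f_i$, and its Hessian is at least $\sum q_i\Hess f_i$. This gives (i). For a unit vector $X$ we have $dr(X)^2\le df(X)^2+2\eps$. Hence $\Hess f+df^2\ge(1-3\eps)g$, and (ii) follows. For $w=e^{-\kappa f}$ the same inequality yields
$$\Hess w\le\kappa w\big((\kappa+1)df^2-(1-3\eps)g\big).$$
Taking the trace against the positive definite tensor $\mathrm{Id}+(p-2)\nu\otimes\nu$, we find that \eqref{operator} for $w$ is at most $\kappa w\big((\kappa+1)(p-1)-(1-3\eps)(n+p-2)\big)\le0$.
\end{proof}

Given $p$, the condition in (iii) can be met for any $0<\kappa<\frac{n-1}{p-1}$ by taking $\eps$ small.

\subsection{Barriers: Existence and estimates}
For $\rho\ge2$ define
\begin{equation}\label{R}
\beta(\rho)=1+\log\Big(1+\frac{V_U(\rho+1)}{c_n}\Big),\qquad R(\rho)=\rho+\frac12\log\beta(\rho)+\log\frac{12}\eps .
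\end{equation}
The first theorem produces an admissible function for which the difference from $r$ changes by a fixed amount across an angle of order $e^{-\rho}$.

\begin{thm}\label{step}
Let $\rho\ge2$, and let $S\subset U$ be a nonempty set whose $e^{6-\rho}$-neighbourhood is contained in $U$. There is a continuous function $\psi$ on $M$, smooth on $\{r>\rho\}$, such that:
\begin{enumerate}
\item[(i)] $r-1\le\psi\le r+8$ on $M$.
\item[(ii)] $\psi\le r+1$ at the points with $r\ge\rho$ and $\theta\in S$.
\item[(iii)] $\psi\ge r+7$ at the points with $r\ge1$ and $\angle(\theta,S)\ge e^{6-\rho}$.
\item[(iv)] $\psi$ is $\eps$-admissible at the points with $r\ge R(\rho)$.
\end{enumerate}
\end{thm}

Under the growth condition these functions can be assembled into a barrier.

\begin{thm}\label{barrier}
Assume \eqref{growth}. Let $\xi\in U$ and $0<\gamma<\pi/2$ be such that the closed cap of radius $2\gamma$ about $\xi$ lies in $U$, and put $\alpha(x)=\angle(\theta(x),\xi)$. For every sufficiently large $T$ there is $\Psi\in C^\infty(M)$ such that:
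\begin{enumerate}
\item[(i)] $\Psi\ge r-T$ on $\{\alpha\le\gamma,\ r\ge1\}$.
\item[(ii)] $\{\Psi>-1\}\subset\{\alpha<2\gamma,\ r>T-10\}$.
\item[(iii)] $\Psi$ is $\eps$-admissible at every point of $\{\Psi>-1\}$.
\end{enumerate}
\end{thm}

\subsection{Proofs of the theorems}
\mbox{}

\medskip
\noindent{\bf Proof of Theorem \ref{step}.} Let $Z$ be a maximal subset of $\exp_o(\rho S)$ whose points have mutual distances at least $1$. The balls $B(z,\frac12)$, $z\in Z$, are disjoint and lie in $B(o,\rho+1)$. By Lemma \ref{triangles}(ii), each point of $B(z,\frac12)$ has its direction within $e^{6-\rho}$ of $\theta(z)$, and hence in $U$. Theorem \ref{comparison}(iii) now gives $\#Z\le V_U(\rho+1)/c_n$.

Put $Z'=Z\cup\{o\}$ and $\beta=\beta(\rho)$, so that $\#Z'\le e^\beta$. Set $F_o=r+8$ and $F_z=d_z+\rho$ for $z\in Z$, and define
$$\psi=-\frac1\beta\log\sum_{z\in Z'}e^{-\beta F_z}.$$
This function is smooth on $\{r>\rho\}$, and
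\begin{equation}\label{softmin}
\min_{z\in Z'}F_z-1\le\psi\le\min_{z\in Z'}F_z .
\end{equation}
Since $F_z\ge r$ for all $z$, we get (i). If $\theta(x)\in S$ and $r(x)\ge\rho$, then some $z\in Z$ lies within distance $1$ of $\exp_o(\rho\,\theta(x))$. For this $z$ we have $F_z(x)\le r(x)+1$, which is (ii). In the situation of (iii), Lemma \ref{triangles}(ii) shows that $F_z\ge r+8$ for all $z$, and we use \eqref{softmin} again.

It remains to prove (iv). Let $r\ge R(\rho)$. By Lemma \ref{triangles}(i) and \eqref{R},
\begin{equation}\label{close}
|\nabla d_z-\nabla r|\le4e^{\rho-r}\le\frac{\eps}{3\sqrt\beta}\qquad\text{for all }z\in Z'.
\end{equation}
The weights $q_z=e^{-\beta F_z}/\sum_{z'}e^{-\beta F_{z'}}$ have sum $1$, and $\nabla\psi=\sum q_z\nabla d_z$. This gives the two conditions on the gradient. For a unit vector $X$, put $X_z=\langle\nabla d_z,X\rangle$. Differentiating once more,
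$$\Hess\psi(X,X)=\sum_zq_z\Hess d_z(X,X)-\beta\Big(\sum_zq_zX_z^2-\Big(\sum_zq_zX_z\Big)^2\Big).$$
The last bracket is a variance, so it is at most $\sum_zq_z(X_z-X_o)^2\le\eps^2/(9\beta)$. Moreover, by Theorem \ref{comparison}(i) and \eqref{close},
$$\Hess d_z(X,X)\ge1-X_z^2\ge1-X_o^2-\tfrac23\eps .$$
Therefore $\Hess\psi(X,X)\ge1-\eps-dr(X)^2$, as required. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{barrier}.} We divide the argument into three steps.

\smallskip
\noindent{\it Step 1: Choice of the radii and angles.} The function $R$ is increasing and tends to infinity, and \eqref{growth} implies
\begin{equation}\label{sum}
\sum_{m\ge2}e^{-m}R(m+1)<\infty .
\end{equation}
Let $T\ge R(2)+13$. For $j\ge0$ put $t_j=T+j$, and let $\rho_j$ be the largest integer $m\ge2$ with $R(m)\le t_j-13$. If $\rho_j=m$, then $j<R(m+1)+13$. Consequently
$$\sum_{j\ge0}e^{-\rho_j}\le\sum_{m\ge\rho_0}e^{-m}\big(R(m+1)+14\big).$$
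As $T\to\infty$ we have $\rho_0\to\infty$, so the right-hand side tends to $0$ by \eqref{sum}. We take $T$ so large that $\sum_je^{6-\rho_j}<\gamma/2$, and we define
$$\alpha_{-1}=\gamma,\qquad\alpha_j=\alpha_{j-1}+e^{6-\rho_j}\quad(j\ge0).$$
Then $\alpha_j<\frac32\gamma$, and Theorem \ref{step} applies with $\rho=\rho_j$ and $S=\{\theta:\angle(\theta,\xi)=\alpha_j\}$. Let $\psi_j$ be the resulting function and put $f_j=\psi_j-t_j$. It has the following properties:
\begin{align}
&f_j\le r+8-t_j&&\text{on }M,\label{p1}\\
&f_j\le r+1-t_j&&\text{on }\{\alpha=\alpha_j,\ r\ge t_j-13\},\label{p2}\\
&f_j\ge r+7-t_j&&\text{on }\{\alpha\le\alpha_{j-1},\ r\ge1\},\label{p3}\\
&f_j\text{ is $\eps$-admissible}&&\text{on }\{r\ge t_j-13\}.\label{p4}
\end{align}

\smallskip
\noindent{\it Step 2: Definition and smoothness of $\Psi$.} For $x\ne o$, let $\Psi(x)$ be the regularized maximum of the number $-3$ and of the numbers $f_j(x)$ with $\alpha(x)\le\alpha_j$. By \eqref{p1}, all but finitely many of the latter are less than $-4$ and may be omitted, so this makes sense. Near $o$ all of them may be omitted, and we put $\Psi(o)=-3$.

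Fix $x\ne o$. If $t_j>r(x)+13$, then $f_j<-4$ on $B(x,1)$ by \eqref{p1}, so $f_j$ may be omitted there. Consider one of the finitely many remaining indices $j$. If $\alpha(x)\ne\alpha_j$, then the condition $\alpha\le\alpha_j$ either holds or fails on a whole neighbourhood of $x$. If $\alpha(x)=\alpha_j$, then \eqref{p2} and \eqref{p3} give
$$f_{j+1}(x)\ge r(x)+6-t_j\ge f_j(x)+5 .$$
Hence, near $x$, we have $\alpha<\alpha_{j+1}$ and $f_{j+1}>f_j+1$, and $f_j$ may be omitted on this neighbourhood as well. We conclude that near $x$
\begin{equation}\label{local}
\Psi=\mathrm M(-3,f_{j_1},\dots,f_{j_k})
\end{equation}
for a fixed, possibly empty, set of indices with $t_{j_i}\le r(x)+13$. By \eqref{p4} these functions are smooth near $x$ and $\eps$-admissible at $x$. In particular $\Psi$ is smooth.

\smallskip
\noindent{\it Step 3: The three properties.} On $\{\alpha\le\gamma,\ r\ge1\}$ we have $\Psi\ge f_0\ge r-T$ by \eqref{p3}, which is (i). Where $\alpha\ge2\gamma$ we have $\Psi=-3$, and everywhere $\Psi\le\max(-3,r+8-T)+\frac12$ by \eqref{p1}. This gives (ii). If $\Psi(x)>-1$, then the largest argument in \eqref{local} exceeds $-\frac32$ near $x$, and the constant $-3$ may be omitted. Now (iii) follows from Lemma \ref{admissible}(i). \qed

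\section{Proofs of the main theorems}

We first deduce the positive results from the barriers. We then construct the metric of Theorem \ref{theorem2} and prove the estimates on it which are needed.

\subsection{Solvability}
\mbox{}

\medskip
\noindent{\bf Proof of Theorem \ref{theorem1}.} Let $\xi\in U$, and let $\mathcal N$ be a neighbourhood of $\xi$ in $\overline M$. Choose $\gamma$ small and then $T$ large, so that Theorem \ref{barrier} applies and $\{\Psi>-1\}\subset\mathcal N$. By Lemma \ref{admissible}(ii), the function $\max(e^\Psi,1)$ is convex near every point, hence convex on $M$, and $0$ is a regular value of $\Psi$. So $\Omega=\{\Psi>0\}$ is smoothly bounded and has a convex complement. It contains $\{\alpha\le\gamma,\ r>T\}$. This proves (i).

For (ii), extend $\varphi$ continuously to $\overline M$ and let $A=\max_{\overline M}|\varphi|$. Let $u_k$ be the $p$-harmonic function in $B(o,k)$ which equals $\varphi$ on $\partial B(o,k)$. Since $|u_k|\le A$, a subsequence converges locally uniformly to a bounded $p$-harmonic function $u$.

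Fix $\kappa$ and $\eps$ as in Lemma \ref{admissible}(iii). Let $\xi\in U$ and $\delta>0$, and choose $\Psi$ as above for a neighbourhood $\mathcal N$ on which $|\varphi-\varphi(\xi)|\le\delta$. We claim that
\begin{equation}\label{boundary}
|u_k-\varphi(\xi)|\le\delta+2Ae^{-\kappa\Psi}\qquad\text{in }B(o,k)\cap\{\Psi>0\}.
\end{equation}
Indeed, the right-hand side is a supersolution in this set. The inequality holds on the part of the boundary where $\Psi=0$, because $|u_k-\varphi(\xi)|\le2A$. It holds on the remaining part because there $u_k=\varphi$ and the point lies in $\mathcal N$. So \eqref{boundary} follows from the comparison principle, and it passes to the limit $u$. Since $\Psi(x)\to\infty$ as $x\to\xi$, we get $\limsup_{x\to\xi}|u(x)-\varphi(\xi)|\le\delta$. As $\delta$ is arbitrary, the proof is complete. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{corollary}.} On $B(o,r)$ we have $Ric_g\ge-e^{\phi(r)}$. By Bishop's volume comparison theorem, the volume of this ball is at most $C\exp(nre^{\phi(r)/2})$. Hence, for $U=\bdry$ and large $r$,
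$$\log\log V_U(r)\le\tfrac12\phi(r)+\log r+C,$$
and \eqref{growth} holds. Theorem \ref{theorem1} gives convexity at infinity and the solution for the $p$-Laplacian. Theorem \ref{RT} gives the solution for the minimal graph equation. Uniqueness follows from the comparison principle. \qed

\subsection{Estimates on the warped metric}
Let $n\ge3$ and $M=\R^{n-1}\times(0,\infty)$. We denote by $(s,\omega)\in[0,\infty)\times\Sph^{n-2}$ the polar coordinates of $\R^{n-1}$, by $y$ the last coordinate, and by $o$ the point $s=0$, $y=1$. We consider metrics of the form
\begin{equation}\label{metric}
g=\frac{ds^2+dy^2+H(s,y)^2g_{\Sph^{n-2}}}{y^2},
\end{equation}
where $H$ is smooth, $H\ge s$, and $H=s$ for $s\le1$. The choice $H=s$ gives hyperbolic space. Away from the axis, \eqref{metric} is a warped product over the quadrant $B=\{s>0,\ y>0\}$ of the hyperbolic plane, with warping function $h=H/y$.

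We write $\partial$ and $\partial^2$ for the Euclidean gradient and Hessian in $(s,y)$, and we introduce the operator
$$\D F=\partial^2F-\frac{F_y}y\,(ds^2+dy^2).$$
The quantities $|\partial F|$ and $|\D F|$ are Euclidean norms. The operator $\D$ obeys the same chain and product rules as a Hessian. For instance, $\D\chi(F)=\chi'(F)\D F+\chi''(F)\,dF^2$.

\begin{lem}\label{curvature}
If $\D H\ge0$, then $(M,g)$ is a Hadamard manifold and
\begin{equation}\label{Kbounds}
-\max\Big\{1+\frac{y^2|\D H|}H,\ \Big(1+\frac{y|\partial H|}H\Big)^2\Big\}\le K_g\le-1\qquad\text{for }s>0 .
\end{equation}
The function $r$ and the cone topology are those of hyperbolic space. In particular $r\ge\log(1/y)$.
\end{lem}

\begin{proof}
The metric is hyperbolic near the axis and dominates the hyperbolic metric, so it is smooth and complete. In the hyperbolic plane,
\begin{equation}\label{hyphess}
\Hess_BF=\D F+\frac1y\,(dy\otimes dF+dF\otimes dy).
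\end{equation}
In particular $\Hess_B(1/y)=g_B/y$, and the product rule gives
$$\Hess_Bh=h\,g_B+\frac1y\,\D H\ge h\,g_B .$$
Every point of $B$ lies on a unit speed geodesic leaving the axis orthogonally. Along it, $h$ is a positive function $k(\tau)$ with $k''\ge k$, and $k=\sinh\tau$ for small $\tau$. Thus $k'>0$ and $k'^2-k^2$ is nondecreasing, so that $|\nabla h|^2\ge1+h^2$. On the other hand, $|\nabla h|/h\le1+y|\partial H|/H$. By Theorem \ref{warped}, all eigenvalues of the curvature operator lie between the bounds in \eqref{Kbounds}. Finally, the geodesics issuing from $o$ do not depend on $H$, which gives the last statement.
\end{proof}

From now on $\phi$ is as in Theorem \ref{theorem2}, with $a=1$. The divergence of the integral in \eqref{criterion} enters only through the next lemma.

\begin{lem}\label{profile}
There is a smooth nonincreasing function $\eta:(0,\infty)\to(0,\infty)$ such that:
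\begin{enumerate}
\item[(i)] $\eta(w)\le\frac1{2w}$ for all $w$, and $\eta(w)\ge cw^{-3/2}$ for large $w$, with $c>0$.
\item[(ii)] $\eta'/\eta\to0$ and $\eta''/\eta\to0$ as $w\to\infty$.
\item[(iii)] $\int^\infty\eta(w)\,dw=\infty$.
\item[(iv)] $\phi(r)\ge44w$ whenever $r\ge\log(1/\eta(w))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r_0(w)=\inf\{r\ge0:\phi(r)\ge44w\}$ and $\eta_0(w)=\min\{e^{-r_0(w)},1/w\}$. By Fubini's theorem,
$$\int_0^\infty e^{-r_0(w)}dw=\frac1{44}\int_0^\infty e^{-r}\phi(r)\,dr=\infty .$$
It follows that $\int^\infty\eta_0=\infty$. Indeed, either $\eta_0=e^{-r_0}$ for all large $w$, or there are arbitrarily large $w$ with $\eta_0(w)=1/w$, and for these $\int_{w/2}^w\eta_0\ge\frac12$ by monotonicity. Since $\phi(r)\ge e^{2r/3}$ for large $r$, we also have $\eta_0(w)\ge(44w)^{-3/2}$ for large $w$.

Take a smooth probability density $k$ with compact support in $(1,2)$ and put
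$$\eta(w)=\frac12\int\eta_0(\tau w)k(\tau)\,d\tau=\frac1{2w}\int\eta_0(\tau)k(\tau/w)\,d\tau .$$
Then $\eta$ is smooth and nonincreasing, and $\frac12\eta_0(2w)\le\eta(w)\le\frac12\eta_0(w)$. This gives (i), (iii) and (iv). Differentiating the second formula, we obtain $|\eta'|\le Cw^{-2}$ and $|\eta''|\le Cw^{-3}$, and (ii) follows from (i).
\end{proof}

We now define the building blocks of $H$. Let $\lambda\ge1$ be so large that $|\eta'|,|\eta''|\le\eta/2$ on $[\lambda,\infty)$. By Lemma \ref{profile}(iii), the relation
$$s=1+\int_0^v\eta(\lambda+w)\,dw$$
defines a smooth function $v=v_\lambda(s)$ on all of $[1,\infty)$. In what follows, $\eta$, $\eta'$ and $\eta''$ are evaluated at $\lambda+v(s)$. Thus
\begin{equation}\label{v}
v_s=\frac1\eta\ge2\lambda,\qquad0\le v_{ss}=-\frac{\eta'}{\eta^3}\le\frac1{2\eta^2}.
\end{equation}
Let $\chi(\tau)=\exp\big(\tau-\frac1{\tau-1}\big)$ for $\tau>1$ and $\chi(\tau)=0$ for $\tau\le1$. With $q=1/(\tau-1)$ we have, for $\tau>1$,
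$$\chi'=(1+q^2)\chi,\qquad\chi''=\big(1+q^2+q^2(1-q)^2\big)\chi .$$
Hence $\chi$ is smooth and $0\le\chi',\chi''\le C(1+\chi)$. On the set $\{s>1,\ y<\eta\}$ we put
$$Q=\eta^2-y^2,\qquad G=e^vQ^2,\qquad H_\lambda=\chi(G^{11}),$$
and we extend $H_\lambda$ by zero. Since $G<1$ near the points where $s=1$ or $y=\eta$, the function $H_\lambda$ is smooth and its support lies in $\{s>1,\ y<\eta\}$.

\begin{lem}\label{block}
We have $\D H_\lambda\ge0$. On the support of $H_\lambda$,
$$|\partial H_\lambda|\le Ce^{11v}(1+H_\lambda),\qquad|\D H_\lambda|\le Ce^{22v}(1+H_\lambda),$$
with an absolute constant $C$.
\end{lem}

\begin{proof}
We have $Q_s=2\eta'$, $Q_y=-2y$ and $\D Q=(2+2\eta''/\eta)\,ds^2$. Therefore
$$\D G=e^v\Big[2\,(dQ+v_sQ\,ds)^2+Q\Big((v_{ss}-v_s^2)Q+4+\frac{4\eta''}\eta\Big)ds^2\Big].$$
Since $0<Q\le\eta^2$, it follows from \eqref{v} that $(v_{ss}-v_s^2)Q\ge-1$, while $4+4\eta''/\eta\ge2$. So $\D G\ge0$. As $\tau\mapsto\chi(\tau^{11})$ is convex and nondecreasing for $\tau\ge0$, we get $\D H_\lambda\ge0$. The same formulas, together with $y<\eta\le1$, show that $G$, $|\partial G|$ and $|\D G|$ are at most $Ce^v$. The two estimates now follow from the chain rule.
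\end{proof}

The last lemma describes the drift created by $H_\lambda$. Put $t=\log(1/y)$ and
$$\Omega_\lambda=\{(s,y):\ 2<s<4,\ \ 3v<t<5v\}.$$
This set has compact closure in $B$. Gradients, Hessians and inner products below are those of $g_B$.

\begin{lem}\label{drift}
Let $H_*\ge1$ be a smooth function on $[2,4]\times(0,1]$ such that $H_*$ and $|\partial H_*|$ are bounded, and let $m>0$. If $\lambda$ is large enough, then for $h=(H_*+H_\lambda)/y$ and for each of the three functions $\ell=t-5v$, $\ell=3v-t$, $\ell=v(2)-v$, we have
$$\langle\nabla\log h,\nabla\ell\rangle\le-m,\qquad|\Hess_Be^\ell|\le C_0e^\ell\qquad\text{on }\overline\Omega_\lambda .$$
Here $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
All limits are taken as $\lambda\to\infty$ and are uniform on $\overline\Omega_\lambda$. On this set $v\ge2\lambda$ by \eqref{v}, so that $cv^{-3/2}\le\eta\le1$, after decreasing $c$. Also $e^{-5v}\le y\le e^{-3v}$. Hence
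$$y/\eta\to0,\qquad Q=(1+o(1))\eta^2,\qquad G\ge c'v^{-6}e^v\to\infty .$$
We have $|\nabla t|=1$ and $|\nabla v|=y/\eta\le1$. By \eqref{hyphess} and \eqref{v}, the Hessians of $t$ and $v$ are bounded by an absolute constant. This proves the second estimate.

Next, by Lemma \ref{profile}(ii),
$$\partial_s\log G=\frac1\eta+\frac{4\eta'}Q=\frac{1+o(1)}\eta,\qquad\partial_y\log G=-\frac{4y}Q=-(4+o(1))\frac y{\eta^2}.$$
Moreover $\nabla\log H_\lambda=(1+o(1))\,11G^{11}\,\nabla\log G$. Put $\Theta=11G^{11}y^2/\eta^2$, and note that $\Theta\ge c''v^{-66}e^{v}\to\infty$. We obtain
$$\langle\nabla\log H_\lambda,\nabla v\rangle=(1+o(1))\Theta,\qquad\langle\nabla\log H_\lambda,\nabla t\rangle=(4+o(1))\Theta .$$
Since $H_\lambda\to\infty$, the vector
$$\nabla\log h=\frac{H_\lambda}{H_*+H_\lambda}\,\nabla\log H_\lambda+\frac{\nabla H_*}{H_*+H_\lambda}+\nabla t$$
satisfies the same two relations. Thus $\langle\nabla\log h,\nabla\ell\rangle=-(1+o(1))\Theta$ for each of the three functions $\ell$.
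\end{proof}

\subsection{Nonsolvability}
\mbox{}

\medskip
\noindent{\bf Proof of Theorem \ref{theorem2}.} We use the metric \eqref{metric} with
$$H=s+\sum_{m\ge1}H_{\lambda_m}.$$

\smallskip
\noindent{\it Step 1: Choice of the $\lambda_m$.} We choose an increasing sequence $\lambda_m\ge m$ by induction, starting from a large $\lambda_1$. Suppose that $\lambda_1,\dots,\lambda_{m-1}$ are given. By Lemma \ref{block}, the function $H_*=s+\sum_{i<m}H_{\lambda_i}$ and its Euclidean gradient are bounded on $[2,4]\times(0,1]$. We take $\lambda_m$ so large that Lemma \ref{drift} holds for this $H_*$ and this $m$, and that the strip $\{y\le1/(2\lambda_m)\}$ is disjoint from $\overline\Omega_{\lambda_i}$ for all $i<m$.

The support of $H_{\lambda_m}$ lies in this strip. Hence the sum defining $H$ is locally finite, and $H=H_*+H_{\lambda_m}$ near $\overline\Omega_{\lambda_m}$. So the conclusion of Lemma \ref{drift} holds on $\overline\Omega_{\lambda_m}$ for $h=H/y$.

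\smallskip
\noindent{\it Step 2: The curvature.} By Lemmas \ref{curvature} and \ref{block}, $(M,g)$ is a Hadamard manifold with $K_g\le-1$. Outside the supports of the $H_{\lambda_m}$ we have $K_g=-1$. At a point in the support of $H_{\lambda_m}$ we have $y<\eta\le1$ and $1+H_{\lambda_m}\le H$. There $r\ge\log(1/y)>\log(1/\eta)$, and Lemma \ref{profile}(iv) gives
$$\phi(r)\ge44\big(\lambda_m+v_{\lambda_m}(s)\big).$$
Insert this in Lemma \ref{block} and sum over those $m$ for which the support contains the point. Since $\sum_me^{-11\lambda_m}\le1$, we get
$$\frac{|\partial H|}H\le Ce^{\phi(r)/4},\qquad\frac{|\D H|}H\le Ce^{\phi(r)/2},$$
with an absolute constant $C$. By \eqref{Kbounds}, $K_g\ge-Ce^{\phi(r)/2}$ at such a point. As $\phi(r)\ge44\lambda_1$ there, we obtain $K_g\ge-e^{\phi(r)}$ if $\lambda_1$ was chosen large enough.

\smallskip
\noindent{\it Step 3: A supersolution.} With $v=v_{\lambda_m}$, consider on $\Omega_{\lambda_m}\times\Sph^{n-2}$ the function
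$$W_m=e^{t-5v}+e^{3v-t}+e^{v(2)-v}.$$
By Lemma \ref{drift}, $\langle\nabla\log h,\nabla W_m\rangle\le-mW_m$ and $|\Hess_BW_m|\le C_0W_m$. In particular $\nabla W_m\ne0$. This gradient is tangent to $B$, so Theorem \ref{warped} gives
$$\Delta W_m+b\,\Hess W_m(\nu,\nu)\le\big((2+|b|)C_0-(n-2)m\big)W_m .$$
Fix one of the equations in the statement. Since $n\ge3$, the right-hand side is negative for all large $m$, and then $W_m$ is a supersolution. Only a bound on $|b|$ has been used, so this conclusion is not affected by rescaling the metric.

\smallskip
\noindent{\it Step 4: Conclusion.} By Lemma \ref{curvature}, $\bdry=\{y=0\}\cup\{\infty\}$ with its usual topology. Choose a continuous $\varphi:\bdry\to[0,1]$ with $\varphi=1$ on the sphere $\{s=3\}$ and $\varphi=0$ on the sphere $\{s=4\}$. Suppose that $u\in C(\overline M)$ is a solution with boundary values $\varphi$. Then $0\le u\le1$.

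Let $\delta_m$ be the maximum of $u$ on the part $\{s=4\}$ of the boundary of $\Omega_{\lambda_m}\times\Sph^{n-2}$. On this part $y\le e^{-6\lambda_m}$, so $\delta_m\to0$ by the continuity of $u$. On the rest of the boundary we have $s=2$, $t=3v$ or $t=5v$, and therefore $W_m\ge1$. For large $m$ the comparison principle gives
$$u\le\delta_m+W_m\qquad\text{in }\Omega_{\lambda_m}\times\Sph^{n-2}.$$
Fix $\omega\in\Sph^{n-2}$, and let $x_m$ be the point with this angular coordinate, $s=3$ and $t=4v(3)$. By \eqref{v},
$$W_m(x_m)=2e^{-v(3)}+e^{v(2)-v(3)}\le3e^{-2\lambda_m}.$$
Hence $u(x_m)\to0$. But $x_m$ converges to a point of $\bdry$ at which $\varphi=1$, a contradiction. So the Dirichlet problem at infinity is not solvable for any of the equations considered. By Theorem \ref{RT}, $M$ is not convex at infinity. \qed

\end{document}
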